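# Local orthogonal Fourier bases on graphs of dimension at most three, and Lin's theorem for four real matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** On graphs of asymptotic dimension at most three, every banded real symmetric matrix is diagonalized, to any accuracy in operator norm, by an exactly orthogonal matrix whose bandwidth is independent of the size of the graph. This gives critically sampled, orthogonal, compactly supported, frequency-selective filter banks on all planar graphs and on all graphs of Beurling dimension less than four. The diagonalization theorem fails in dimension four. The same method shows that four almost commuting real symmetric matrices are close to commuting ones, with the optimal exponent 1/2. It also shows that real gapped Hamiltonians in three dimensions have exponentially localized Wannier bases, with no periodicity assumption.

## 1. Results

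### 1.1 Graph filter banks

A matrix indexed by the vertices of a graph has *bandwidth* at most σ if its entries vanish between vertices at distance greater than σ. Norms are operator norms.

Jiang, Cheng and Sun [1] construct localized filter banks, with bounds independent of the size of the graph, on graphs of *Beurling dimension* d:
$$|B(v,r)|\le D(r+1)^d .\tag{1}$$
Their filter banks are redundant. They omit downsampling because it is unclear how to define it on a large irregular graph.

The underlying problem is to have critical sampling, orthogonality, compact support and frequency selectivity together. Known designs give up part of this.

- The orthogonal graph-QMF banks are not exactly localized, and their compactly supported variants are not orthogonal. Both rely on bipartite decompositions [2].
- Designs for arbitrary graphs use a full eigendecomposition [3], change the inner product [4], or have nonlocal synthesis filters [5].

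A class of graphs has *asymptotic dimension at most d* if for every r there is r′ with the following property. Each graph in the class has a (d+1)-colouring of its vertices in which every monochromatic chain with steps of length at most r has diameter at most r′.

Planar graphs, and all proper minor-closed classes, have asymptotic dimension at most 2 [6]. For fixed D and d<4, the graphs satisfying (1) have asymptotic dimension at most 3 [7].

**Theorem A.** *Let 𝒢 be a class of finite graphs of asymptotic dimension at most 3. For every σ and ε>0 there is R with the following property. If Γ∈𝒢 and L is a real symmetric matrix on Γ of bandwidth at most σ, then*
$$\|L-U\Lambda U^T\|\le\varepsilon\|L\|,\qquad U=B_1B_2B_3B_4,$$
*where Λ is real diagonal and each $B_i$ is real orthogonal and block diagonal for a partition of Γ into sets of diameter at most R.*

To obtain a filter bank, take L to be a Laplacian and partition ℝ into intervals $I_j$. Put $\Gamma_j=\{v:\Lambda_{vv}\in I_j\}$, and let channel j send x to $(U^Tx)|_{\Gamma_j}$.

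- The sets $\Gamma_j$ partition the vertices, so the bank is critically sampled.
- Synthesis is U. Analysis and synthesis each take four rounds of local computation.
- By the Davis–Kahan sin θ theorem, the restriction of channel j to the spectral subspace of L at distance at least γ from $I_j$ has norm at most ε‖L‖/γ.
- Under (1), the Schur test bounds U and $U^T$ on every $\ell^p$ by $(D(4R+1)^d)^{1/2}$.

The dimension threshold is sharp.

**Theorem B.** *There are $\varepsilon_0>0$ and finite simple 36-regular graphs $\Gamma_n$, with $|B(v,r)|\le320(2r+1)^4$, whose normalized Laplacians $L_n$ have the following property. If R≥1 is an integer and n>8R, then $\|L_n-U\Lambda U^T\|>\varepsilon_0$ for every real diagonal Λ and every orthogonal U of bandwidth at most R.*

The closest operator-algebraic results concern complex matrices. The real rank zero theorem of An and Liu [8] applies to the uniform Roe algebra of ℤ. Li and Willett [9] showed that real rank zero fails for ℤ². Reality is therefore essential in Theorem A.

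### 1.2 Almost commuting matrices

Lin [10] proved that two almost commuting Hermitian matrices are close to commuting ones, uniformly in their size. Kachkovskiy and Safarov [11] obtained the optimal exponent 1/2. Loring and Sørensen [12] proved Lin's theorem for two real symmetric matrices. The statement fails for three Hermitian matrices [13] and for five real symmetric matrices [14]. To my knowledge, the cases of three and four real symmetric matrices were open; see [15] for recent work.

**Theorem C.** *There is an absolute constant C with the following property. For all k and all real symmetric k×k matrices $A_1,\dots,A_4$, there are commuting real symmetric matrices $A_1',\dots,A_4'$ with*
$$\max_j\|A_j-A_j'\|\le C\max_{i,j}\|[A_i,A_j]\|^{1/2}.$$

The exponent is optimal by scaling.

### 1.3 Wannier bases

Exponentially localized Wannier bases are known to exist in dimension one [16], and for periodic time-reversal symmetric systems in dimension at most three [17]. Without periodicity, higher dimensions were treated in [18] under additional spectral gap hypotheses. Bols [19] recently settled the case of ℤ², where the criterion is a vanishing Chern number.

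**Theorem D.** *Let 𝓗 be a real Hilbert space. Let P be an orthogonal projection on ℓ²(ℤ³;𝓗) with compact diagonal blocks $P_{xx}$ and with $\|P_{xy}\|\le Ce^{-\gamma|x-y|}$, γ>0. Then Ran P has an orthonormal basis $(w_s)$, with centres $x_s\in\mathbb Z^3$, such that $\|w_s(x)\|\le C'e^{-\gamma'|x-x_s|}$ for constants C′,γ′>0 independent of s.*

By the standard Combes–Thomas estimates, this covers the Fermi projection of −Δ+V on ℝ³ for any bounded real V and any Fermi energy in a spectral gap.

### 1.4 Method and scope

Theorems A, C and D follow from Theorem E below, which says that every local projection has a local orthonormal basis. K-theory gives such a basis after auxiliary dimensions are added (§4). The main new step is to remove those dimensions without assuming any lower bound on the local rank of the projection (§3). Lin's theorem is not used.

The constants come from compactness arguments and are not explicit. No efficient design algorithm is claimed.

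## 2. Local operators

Hilbert spaces and C\*-algebras are real unless stated otherwise.

A *coarse space* is a set X with a family of relations, called entourages. The family contains the diagonal and is closed under subsets, finite unions, inverses and composition. Whenever we choose an entourage E, we take it symmetric and reflexive.

Write E[Y] for the E-neighbourhood of Y. The *E-components* of Y are the components of the graph that E induces on Y. A family of sets $U_i$ is *uniformly bounded* if $\bigcup U_i\times U_i$ is an entourage. We write asdim X≤d if, for every E, X can be partitioned into d+1 *colours* whose E-components are uniformly bounded.

Assume asdim X≤3 and put Ω=X×ℤ. The entourages of Ω are the subsets of the relations E×{|a−b|≤r}. Product colourings show that eight colours suffice for Ω at every scale.

A *module* is a Hilbert space H with an orthonormal basis whose vectors have positions in Ω, subject to the following condition.

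> (∗) For each bounded B⊂X, only finitely many basis vectors lie over B×ℤ.

For Y⊂Ω, let $H_Y$ be the closed span of the basis vectors over Y, and let $\chi_Y$ be the projection onto it.

A bounded operator between modules is *controlled* if the pairs of positions of its nonzero entries form an entourage. It is *local* if it is a norm limit of controlled operators.

For local projections, write P∼Q if P=W\*W and Q=WW\* with W local. Write P≲Q if P∼Q′≤Q for some Q′. Call P *free* if $P\sim1_F$ for some module F.

**Theorem E.** *If asdim X≤3, every local projection on a module over X×ℤ is free.*

We use three elementary facts.

- **(F1)** If T is local and T\*T is invertible, then $\operatorname{pol}T=T(T^*T)^{-1/2}$ is a local isometry with the same range as T. If ‖T−V‖≤δ<1 for an isometry V, then ‖pol T−V‖≤2δ.
- **(F2)** Local projections at distance less than 1 are equivalent.
- **(F3)** A projection that is block diagonal for a uniformly bounded partition of Ω is free. To see this, choose an orthonormal basis of its range in each block and position those vectors in that block.

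## 3. Compression and cancellation

First we move P to a module built from pieces that P dominates.

**Proposition 1.** *For every local projection P there are modules $G_1,\dots,G_8$ such that $1_{G_i}\lesssim P$ for each i and $P\lesssim1_{G_1\oplus\dots\oplus G_8}$.*

*Proof.* Let δ=1/25. Choose a self-adjoint T, supported in an entourage E, with ‖T−P‖≤δ. Colour Ω at scale E, and let $\chi_1,\dots,\chi_8$ be the colour projections.

Each $\chi_iT\chi_i$ is block diagonal with uniformly bounded blocks. Let $q_i\le\chi_i$ be its spectral projection for (2δ,∞). By (F3), $q_i\sim1_{G_i}$ for a module $G_i$. Since $q_iPq_i\ge\delta q_i$, polar decomposition of $Pq_i$ gives $q_i\lesssim P$.

On the other hand,
$$\|P(\chi_i-q_i)P\|=\|(\chi_i-q_i)P(\chi_i-q_i)\|\le3\delta .$$
So $q=\sum q_i$ satisfies PqP≥(1−24δ)P. Polar decomposition of qP gives P≲q. ∎

The next lemma cuts Ω into bounded cells whose boundaries carry few basis vectors, however unevenly those vectors are distributed.

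**Lemma 2.** *Let G be a module and E an entourage. There is a uniformly bounded partition of Ω into cells such that, with*
$$\partial=\{\omega:E[\omega]\text{ is not contained in one cell}\},$$
*the basis of $G_\partial\oplus G_\partial$ admits a controlled injection into the basis of G.*

*Proof.* Let ρ be the path metric of the graph (Ω,E), possibly infinite. Let g(Y)=dim $G_Y$. Take an eight-colouring at scale $E^{64}$, and let U range over the $E^{64}$-components of the colours. The sets $U^+=\{\rho(\cdot,U)\le31\}$ are uniformly bounded. Those of the same colour are disjoint, so each point lies in at most eight of them.

The sixteen shells $\{\rho(\cdot,U)\in\{2t,2t+1\}\}$, 0≤t≤15, partition $U^+$. Choose $t_U$ so that the corresponding shell $S_U$ satisfies $g(S_U)\le g(U^+)/16$. Put $U'=\{\rho(\cdot,U)\le2t_U\}$.

Place two points in the same cell when they belong to exactly the same sets U′. These sets cover Ω, so the cells are uniformly bounded. Every point of ∂ lies in some $S_U$.

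For each basis vector s of $G_\partial\oplus G_\partial$, choose U(s) with s over $S_{U(s)}$. Allow s to be matched with any of the finitely many basis vectors of G over $U(s)^+$. For a finite set 𝒮 of such vectors s,
$$|\mathcal S|\le\sum_{U\in U(\mathcal S)}2g(S_U)\le\frac18\sum_{U\in U(\mathcal S)}g(U^+)\le g\Big(\bigcup_{U\in U(\mathcal S)}U^+\Big).$$
Hall's marriage theorem for families of finite sets gives the injection. ∎

**Proposition 3 (cancellation).** *If $1_G\lesssim P$ and $P\oplus1_G$ is free, then P is free.*

*Proof.* Write $P\sim P'\oplus1_G$. Then $P'\oplus1_G\oplus1_G\sim1_F$ for a module F. So there is a local isometry V:G⊕G→F with 1−VV\*∼P′.

Choose T, supported in an entourage E, with ‖T−V‖≤1/10, and apply Lemma 2. Let $V_0$ and $T_0$ be the restrictions of V and T to $(G\oplus G)_{\Omega\setminus\partial}$.

The operator $T_0$ is block diagonal for the cells, and hence so is its range projection Q. By (F1), $\|Q-V_0V_0^*\|\le2/5$. Therefore
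$$P'\oplus1_{G_\partial\oplus G_\partial}\sim1-V_0V_0^*\sim1-Q,$$
and 1−Q is free by (F3).

Lemma 2 gives $1_G\sim1_{G_\partial\oplus G_\partial}\oplus1_{G'}$, where G′ is spanned by the unmatched basis vectors. Thus $P\sim(1-Q)\oplus1_{G'}$ is free. ∎

The plan of proving a stable statement and then absorbing the added summand is familiar from C\*-algebra classification; see for example [20].

## 4. Stable freeness

**Proposition 4.** *If P is a local projection on a module H, then $P\oplus1_{H^k}$ is free for some finite k.*

*Proof of Theorem E, given Proposition 4.* By Proposition 1, P is equivalent to a local projection on $G=\bigoplus G_i$. By Proposition 4, $P\oplus1_{G^k}$ is free. Since $1_{G_i}\lesssim P$, Proposition 3 removes the 8k summands one at a time. ∎

The proof of Proposition 4 is a Mayer–Vietoris argument in the tradition of [21]. The dimension threshold reflects the vanishing of $K_{-1},K_{-2},K_{-3}$ of ℝ, as in class AI of Kitaev's periodic table [22].

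We use the following standard properties of real K-theory [23]:

- homotopy invariance, continuity and long exact sequences;
- $K_q(C_0(\mathbb R^m,B))=K_{q+m}(B)$ and $K_{q-4}(B)=K_q(B\otimes\mathbb H)$;
- $K_q(\mathbb R)=0$ for q=−1,−2,−3, and $K_{-4}(\mathbb R)=\mathbb Z$;
- the natural exact sequence
$$K_{q-1}(B)\to K_q(B)\to K_q(B\otimes\mathbb C)\to K_{q-2}(B).\tag{2}$$

### 4.1 Products of matrix algebras

**Lemma 5.** *Let $B=\prod_\lambda M_{k_\lambda}(\mathbb R)$ be a bounded product. Then $K_q(B)=0$ for q=−1,−2,−3, and the coordinate map $K_{-4}(B)\to\prod_\lambda\mathbb Z$ is injective.*

*Proof.* Projections over B⊗ℍ or B⊗ℂ with equal ranks in every coordinate are equivalent. So $K_0$ of either algebra injects into ∏ℤ. Every complex or quaternionic unitary matrix is the exponential of a skew-adjoint matrix of norm at most π. So $K_1$ of either algebra vanishes. This settles q=−4 and q=−3.

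For a single matrix algebra, the map $K_{-2}(B\otimes\mathbb C)\to K_{-4}(B)$ is injective by (2). Taking coordinates shows that it is injective for the product. Now (2) gives first $K_{-2}(B)=0$ and then $K_{-1}(B)=0$. ∎

If each $B^n$ is such a product, then $K_q(\bigoplus B^n)\to K_q(\prod B^n)$ is injective for every q, as evaluation at each n shows. Hence
$$K_q\Big(\prod B^n\Big/\bigoplus B^n\Big)=K_q\Big(\prod B^n\Big)\Big/\bigoplus K_q(B^n).\tag{3}$$
This group vanishes for q=−1,−2,−3. For q=−4, a class vanishes exactly when its integer coordinates vanish for all large n.

### 4.2 A Mayer–Vietoris lemma

Let Σ={0,1,2,3}⊔{e,o}. Consider the space
$$\mathbb V=\big(\mathbb R^{\{0,1,2,3\}}/\text{constants}\big)\times\big(\mathbb R^{\{e,o\}}/\text{constants}\big)\cong\mathbb R^4 .$$
For t∈𝕍, let α(t)⊂Σ consist of the indices of the minimal coordinates in each of the two factors. Below, α and β always denote subsets of Σ that meet both parts.

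The stratum {t:α(t)=α} is homeomorphic to $\mathbb R^{4-p}$, where p=|α|−2 is its codimension. It is closed in the open set $O_\alpha=\{t:\alpha(t)\subset\alpha\}$.

Suppose $A_\alpha$ are C\*-subalgebras of a C\*-algebra A, with $A_\beta\subset A_\alpha$ whenever α⊂β. Put
$$\mathcal M(A_\bullet)=\{f\in C_0(\mathbb V,A):f(t)\in A_{\alpha(t)}\text{ for all }t\}.$$
A partition of unity shows that this is the closed span of the algebras $C_0(O_\alpha,A_\alpha)$.

**Lemma 6.** *Let $I_i$, i∈Σ, be closed ideals of A with $I_0+\dots+I_3=I_e+I_o=A$. Put $A_\alpha=\bigcap_{i\in\alpha}I_i$. Then the inclusion $\mathcal M(A_\bullet)\subset C_0(\mathbb V,A)$ induces an isomorphism on K-theory.*

*Proof.* Induct on the number of the $I_i$ that differ from both 0 and A.

If J is such an ideal, equip J with the ideals $I_i\cap J$, and equip A/J with the images of the $I_i$. The hypotheses persist and the number decreases. The sequence
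$$0\to\mathcal M(J_\bullet)\to\mathcal M(A_\bullet)\to\mathcal M((A/J)_\bullet)\to0$$
is exact. Surjectivity follows from the description by spans, because an intersection of closed ideals equals their product. The five lemma completes the inductive step.

In the base case we may assume A≠0. Then $\mathcal M(A_\bullet)=C_0(O_\alpha,A)$, where $\alpha=\{i:I_i=A\}$. In each factor of 𝕍, the condition defining $O_\alpha$ is either vacuous or reads
$$\min_{i\notin\alpha}t_i-\min_{i\in\alpha}t_i>0 .$$
Adding s to the coordinates outside α adds s to the left side. So a homeomorphism of that factor carries this set onto an open half-space. The inclusion of algebras is therefore a homotopy equivalence. ∎

### 4.3 Proof of Proposition 4

**Step 1: covers.** Choose entourages $E_j$ of X with $E_j\circ E_j\subset E_{j+1}$, and put $\bar E_j=E_j\times\{|a-b|\le2^j\}$. We can arrange that P is a norm limit of operators each supported in some $\bar E_j$.

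For each n, choose a colouring $X=X_0^n\sqcup\dots\sqcup X_3^n$ with uniformly bounded $E_{n+2}$-components. The $E_n$-components of $Y_i^n=E_n[X_i^n]$ are then uniformly bounded, with a bound that may depend on n.

Cut ℤ into consecutive intervals $D_k$ of length $4\cdot2^n$, and let $D_k^+$ be their $2^n$-neighbourhoods. Define
$$\Omega_i^n=X_i^n\times\mathbb Z\quad(0\le i\le3),\qquad \Omega_e^n=X\times\bigcup_{k\text{ even}}D_k,\qquad\Omega_o^n=X\times\bigcup_{k\text{ odd}}D_k .$$

**Step 2: algebras.** Let 𝓛 be the algebra of local operators on H, and let
$$\mathcal Q=\ell^\infty(\mathbb N,\mathcal L)/c_0(\mathbb N,\mathcal L).$$
Let A⊂𝒬 be the closure of the classes of sequences whose terms are all supported in a single $\bar E_j$. This is a unital C\*-algebra containing the constant sequence P.

Let $I_i$ be the closed ideal of A generated by $(\chi_{\Omega_i^n})_n$. These ideals satisfy the hypotheses of Lemma 6.

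For each n and α, the $\bar E_n$-components of $\bigcap_{i\in\alpha}\bar E_n[\Omega_i^n]$ are uniformly bounded. Let $B_\alpha^n\subset\mathcal L$ be the product of the matrix algebras End$(H_Z)$ over these components Z. Put
$$B_\alpha=\prod_nB_\alpha^n\Big/\bigoplus_nB_\alpha^n\subset\mathcal Q .$$
Then $B_\beta\subset B_\alpha$ for α⊂β.

We also have $A_\alpha\subset B_\alpha$. Indeed, $A_\alpha$ is the product of the ideals $I_i$ with i∈α. It is therefore the closure of classes of sequences $(T_n)$ for which, with j independent of n, $T_n$ is supported in $\bar E_j$ and has all its nonzero rows and columns over $\bigcap_{i\in\alpha}\bar E_j[\Omega_i^n]$. Such a $T_n$ belongs to $B_\alpha^n$ once n≥j.

We thus have inclusions $\mathcal M(A_\bullet)\subset\mathcal M(B_\bullet)\subset C_0(\mathbb V,\mathcal Q)$. By Lemma 6, the class
$$[P]\in K_0(\mathcal Q)=K_{-4}(C_0(\mathbb V,\mathcal Q))$$
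is the image of some $\xi\in K_{-4}(\mathcal M(B_\bullet))$.

**Step 3: the four-dimensional obstruction vanishes.** Let $z\in K_{-4}(B_\Sigma)$ be the image of ξ under evaluation at 0∈𝕍.

The strata for α=Σ∖{e} and α=Σ∖{o} are rays from 0 to infinity. Evaluation along either ray is a homotopy of homomorphisms into $B_\alpha$, from evaluation at 0 to the zero map. So z maps to zero in both groups $K_{-4}(B_\alpha)$.

The blocks of $B_\Sigma^n$ lie over the sets $C\times(D_k^+\cap D_{k+1}^+)$, where C is an $E_n$-component of $\bigcap_iY_i^n$. By (3), z is represented by integers $z^n(C,k)$. We set these to zero on blocks of dimension zero.

The blocks of the two larger algebras lie over the sets $C\times D_k^+$, with k odd and even respectively. Hence, for all large n,
$$z^n(C,k-1)+z^n(C,k)=0\quad\text{for all }C,k.$$
For fixed n and C, condition (∗) gives $z^n(C,k)=0$ when |k| is large. So these integers all vanish for large n, and z=0.

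**Step 4: the other obstructions vanish.** Let $\mathcal N_p\subset\mathcal M(B_\bullet)$ be the ideal of functions that vanish on all strata of codimension greater than p. Restriction to the strata of codimension p gives
$$\mathcal N_p/\mathcal N_{p-1}\cong\bigoplus_{|\alpha|=p+2}C_0(\mathbb R^{4-p},B_\alpha).$$
The group $K_{-4}$ of this quotient is $\bigoplus K_{-p}(B_\alpha)$. By (3), it vanishes for p=1,2,3.

By Step 3, ξ lifts to $\mathcal N_3$. It therefore lifts to $\mathcal N_0=\bigoplus_{|\alpha|=2}C_0(O_\alpha,B_\alpha)$. Consequently [P] lies in the sum of the images of the groups $K_0(B_\alpha)$ in $K_0(\mathcal Q)$.

**Step 5: conclusion.** Write [P]=[f]−[f′], where f and f′ are direct sums of projections in matrix algebras over the $B_\alpha$. If $f'\in M_m(\mathcal Q)$, then for some l,
$$P\oplus1_{m+l}\sim f\oplus(1_m-f')\oplus1_l$$
over 𝒬.

The right side lifts to a sequence of projections $Q_n$, each a direct sum of block diagonal projections. Each $Q_n$ is free by (F3). Lifting the partial isometry and taking polar parts gives $P\oplus1_{H^{m+l}}\sim Q_n$ for large n. ∎

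## 5. Proofs of Theorems C and D

### 5.1 Two tools

Suppose X is a disjoint union of pieces $X_n$, no two of which are joined by an entourage. Modules and local operators then split as direct sums over n.

Given a module $H=\bigoplus H_n$, call N:Ω→ℤ a *coordinate* if |N(ω)−N(ω′)| is bounded on each entourage and N is bounded on the basis of each $H_n$. We also write N for the corresponding diagonal operator on any module.

**Lemma 7.** *Let P be a local projection on H. There are a module F and a local isometry W:F→H onto Ran P with the following property: NW−WN is bounded for every coordinate N for which [N,P] is bounded.*

*Proof.* We use Löwdin orthogonalization. Theorem E gives a local isometry $W_0:F\to H$ onto Ran P. Choose a controlled T with $\|T-W_0\|\le1/4$. Then $PT=W_0(W_0^*T)$ has range Ran P, and ‖1−T\*PT‖≤9/16. Set
$$W=PT(T^*PT)^{-1/2}.\tag{4}$$

No column of T vanishes, so N is bounded on each $F_n$. We may therefore compute commutators piece by piece.

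Write $T=\sum_{|k|\le r}T_k$, where $T_k$ shifts N by k. Each $T_k$ is a Fourier coefficient of $e^{i\theta N}Te^{-i\theta N}$, so $\|T_k\|\le\|T\|$. Hence $NT-TN=\sum kT_k$ is bounded. The Leibniz rule and the binomial series for $(T^*PT)^{-1/2}$ finish the proof. ∎

Next fix a real $g\in C_c^\infty(-1,1)$ with $\sum_{a\in\mathbb Z}g(t-a)^2=1$. For a bounded self-adjoint operator A, define an isometry by
$$V_A\xi=(g(A-a)\xi)_{a\in\mathbb Z}.$$
Let N be multiplication by a. There is a constant c, depending only on g, such that for every bounded Y,
$$\|NV_A-V_AA\|\le1,\qquad\|(1\otimes Y)V_A-V_AY\|\le c\|[A,Y]\|.\tag{5}$$

The first bound follows from $\sum_a(t-a)^2g(t-a)^2\le1$. For the second, Poisson summation gives
$$\sum_ae^{ia\theta}g(A-a)=\sum_{\eta\in\theta+2\pi\mathbb Z}\hat g(\eta)e^{i\eta A}.$$
Now use $\|[e^{i\eta A},Y]\|\le|\eta|\,\|[A,Y]\|$, the rapid decay of ĝ, and Parseval's identity in θ.

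### 5.2 Proof of Theorem C

Suppose the theorem fails. After rescaling, there is a sequence of quadruples $(A_j^n)$, with commutators of norm at most 1, whose distances from commuting real symmetric quadruples tend to infinity.

Define isometries
$$V_n\xi=\big(g(A_4^n-a_4)\cdots g(A_1^n-a_1)\xi\big)_{a\in\mathbb Z^4}.$$
Only finitely many a contribute. So $V_n$ maps into a finite-dimensional space $H_n$ whose basis is positioned in ℤ⁴.

Let $N_j$ be multiplication by $a_j$, and let $P_n=V_nV_n^*$. Applying (5) to each factor gives
$$\|N_jV_n-V_nA_j^n\|\le1+3c,\qquad\|[N_j,P_n]\|\le2+6c .$$

Let X=ℕ×ℤ³, with distinct copies of ℤ³ at infinite distance. Then asdim X=3, and $H=\bigoplus H_n$ is a module over X×ℤ.

The projection $P=\bigoplus P_n$ is local. Indeed, $\theta\mapsto e^{i\theta\cdot N}Pe^{-i\theta\cdot N}$ is Lipschitz in norm. Its Fejér means at θ=0 are real controlled operators that converge to P.

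Take $W=\bigoplus W_n$ from Lemma 7. Then $O_n=V_n^*W_n$ is orthogonal, and
$$A_j^nO_n-O_nN_j=(A_j^nV_n^*-V_n^*N_j)W_n+V_n^*(N_jW_n-W_nN_j)\tag{6}$$
is bounded uniformly in n. The four matrices $O_nN_jO_n^*$ are real symmetric, commute, and stay within a bounded distance of the $A_j^n$. This is a contradiction. ∎

### 5.3 Proof of Theorem D

By the Schur test, P is a norm limit of banded operators. Each $\chi_xP$ is compact, because $P_{xx}$ is. Choose finite-rank projections $q_x\le\chi_x$ with $\sum_x\|(\chi_x-q_x)P\|^2<1$, and put $q=\sum q_x$.

Then ‖P(1−q)P‖<1. Polar decomposition of qP makes P equivalent to a local projection on Ran q, which is a module over ℤ³×{0}. Theorem E therefore gives a local isometry onto Ran P. Forget the last coordinate, and define T and W as in (4).

For an operator S, put $S(\theta)=e^{i\theta\cdot N}Se^{-i\theta\cdot N}$, where N is position in ℤ³. For S=P, T and T\*, this periodic function extends holomorphically to a strip around ℝ³. On a smaller strip, ‖1−(T\*PT)(θ)‖≤3/4.

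The binomial series shows that W(θ) is bounded and holomorphic on this smaller strip. Its Fourier coefficients therefore decay exponentially, which gives $\|W_{xy}\|\le C'e^{-\gamma'|x-y|}$. The columns of W form the required basis. ∎

## 6. Proof of Theorem A

It suffices to treat one locally finite, possibly disconnected graph Γ with asdim Γ≤3, and one banded real symmetric operator L with ‖L‖≤1. Indeed, if no R worked for 𝒢, σ and ε, we could choose a normalized counterexample for each R and take their disjoint union.

### 6.1 A local diagonalizing operator

Let X=ℕ×Γ. Its entourages are the relations that stay within the copies of Γ and have bounded range on each copy. The bound may depend on the copy. Colouring each copy separately shows that asdim X≤3.

Put $H_n=\ell^2(\Gamma\times\{-n,\dots,n\})$ and $P_n=V_{nL}V_{nL}^*$. The (a,b) block of $P_n$ is g(nL−a)g(nL−b). It vanishes for |a−b|≥2, and it is a norm limit of polynomials in L. Hence $P=\bigoplus P_n$ is local over X×ℤ. By (5), ‖[N,P]‖≤2.

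Lemma 7 and the computation (6) give orthogonal operators $O_n=V_{nL}^*W_n:F_n\to\ell^2(\Gamma)$ with
$$\|L-O_n(N/n)O_n^*\|\le C/n,\tag{7}$$
where C is independent of n.

Fix n>2C/ε and forget the ℤ-coordinate. Then $F_n$ is a module over Γ, and $O_n$ is local over Γ. It remains to make $O_n$ banded while keeping it exactly orthogonal.

### 6.2 Exact compact support

An orthogonal operator between modules is a *block map* if it is a direct sum of finite square matrices, and the sets of row and column positions of these matrices are uniformly bounded.

**Lemma 8.** *Every local orthogonal operator between modules over Γ is a norm limit of products of four block maps.*

*Proof.* Now give ℕ×Γ the metric coarse structure, with distinct copies at infinite distance. Bounds must thus be uniform over the copies. This space also has asymptotic dimension at most 3, so Theorem E applies to its modules, placed at ℤ-coordinate 0. Colour the m-th copy with four colours at scale m.

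Call a local orthogonal operator $w=\bigoplus w_m$ *thin* if the distance from $w_m$ to the set of block maps tends to zero. The direct sum of a thin operator and an identity is thin.

*Claim 1. If the source or target of w lies within a bounded distance r of one colour, then w is thin.*

Approximate w closely by an invertible T of bandwidth s. Both modules then lie within r+s of that colour. For m≥2r+3s, the operator $T_m$ is block diagonal for the (r+s)-neighbourhoods of the m-components of the colour. So pol $T_m$ is a block map, and (F1) proves the claim.

*Claim 2. If the source of a local orthogonal u:F→H lies over j colours, then u is a norm limit of products of j thin operators.*

The case j=1 is Claim 1. For j>1, split $F=F_Y\oplus F'$, where Y is one of the colours. Fix a small δ>0. Choose r so that the projection χ onto the part $H_+$ of H within r of Y satisfies $\|(1-\chi)u|_{F_Y}\|\le\delta$. Write $H=H_+\oplus H_-$.

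The isometry $v=\operatorname{pol}(\chi u|_{F_Y})$ is within 2δ of $u|_{F_Y}$. By Theorem E, χ−vv\* is free. So v extends to a local orthogonal operator $w_+:F_Y\oplus K\to H_+$ for some module K. By Claim 1, $w=w_+\oplus1_{H_-}$ is thin.

The orthogonal operator
$$w^*u:F_Y\oplus F'\to F_Y\oplus(K\oplus H_-)$$
is within 2δ of the identity on $F_Y$, and hence so is its adjoint. It is therefore within 4δ of 1⊕S, where S is its lower right block. By (F1), it is within 8δ of 1⊕u′, where u′=pol S is local and orthogonal.

Thus ‖u−w(1⊕u′)‖≤8δ. The source of u′ lies over j−1 colours, so induction proves Claim 2.

Finally, place the given operator on every copy of Γ, apply Claim 2 with j=4, and restrict to one copy with m large. ∎

By Lemma 8 and (7), we may replace $O_n$ by a product $w_1w_2w_3w_4$ of block maps and keep the error below ε.

For each i, choose a bijection $\pi_i$ from the source basis of $w_i$ to its target basis that respects the blocks. Put $\Pi_0=1$ and $\Pi_i=\pi_1\cdots\pi_i$. These bijections move positions by bounded distances. Hence
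$$B_i=\Pi_{i-1}w_i\Pi_i^{-1}$$
is an orthogonal operator on ℓ²(Γ), block diagonal for a uniformly bounded partition of the vertices. Since $w_1w_2w_3w_4=B_1B_2B_3B_4\Pi_4$, we can take $\Lambda=\Pi_4(N/n)\Pi_4^{-1}$. This proves Theorem A. ∎

## 7. Proof of Theorem B

We encode the standard four-dimensional lattice Dirac model in an unweighted graph.

**A real operator with a nontrivial band.** Using the Pauli matrices, put
$$\gamma_0=\sigma_3\otimes1,\qquad\gamma_j=\sigma_1\otimes\sigma_j\quad(j=1,2,3),\qquad\gamma_4=\sigma_2\otimes1 .$$
Let h be the periodic operator on ℓ²(ℤ⁴;ℂ⁴) with symbol
$$h(k)=\Big(1+2\sum_{j=1}^4\cos k_j\Big)\gamma_0+2\sum_{j=1}^4\sin k_j\,\gamma_j=d(k)\cdot\gamma .$$
The vector d(k) never vanishes, so h has a spectral gap at 0.

The map d/|d|:𝕋⁴→S⁴ has degree ±3. Indeed, the preimages of (−1,0,0,0,0) are the points of {0,π}⁴ with three or four coordinates equal to π. The four points of the first kind and the single point of the second kind have opposite Jacobian signs.

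The negative eigenbundle of h is the pullback of the Bott bundle on S⁴. It therefore has $\int\mathrm{ch}_2=\pm3$.

Regard h as a real operator $h_{\mathbb R}$ on ℓ²(ℤ⁴;ℝ⁸). It is symmetric, and each row has exactly 17 nonzero entries, all ±1. Its complexification has symbol equivalent to $h(k)\oplus\overline{h(-k)}$. Both complex conjugation and k↦−k preserve $\int_{\mathbb T^4}\mathrm{ch}_2$. So the negative eigenbundle 𝓔 of $h_{\mathbb R}$ has $\int\mathrm{ch}_2(\mathcal E)=\pm6$.

**The graphs.** Write $h_{\mathbb R}=A_+-A_-$, where $A_\pm$ are 0–1 matrices with disjoint supports. Let s be the swap on ℝ². On ℝ²⁰, let J be the all-ones matrix and Π the matrix of a fixed-point-free involution. Then
$$A=(A_+\otimes1+A_-\otimes s)\otimes\Pi+1\otimes s\otimes(J-\Pi)$$
is the adjacency matrix of a simple 36-regular graph on ℤ⁴×{1,…,320}.

Let $\Gamma_n$, n≥3, be its quotient by nℤ⁴. It satisfies the stated growth bound, and $L_n=1-A_n/36$, where $A_n$ is its adjacency matrix.

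On the subspace where s=−1 and the last factor is constant, A acts as $h_{\mathbb R}-19$. On the orthogonal complement, A≥−18. So A has a gap at −19, and the Bloch bundle below this gap is 𝓔.

**The obstruction.** Suppose n>8R and $\|L_n-U\Lambda U^T\|\le\varepsilon_0$. Lift U and 36(1−Λ) to nℤ⁴-periodic operators Ũ and Λ̃. Here Ũ has lattice range at most R in the sup metric, and it is orthogonal because n>4R.

The operator $\Delta=A-\tilde U\tilde\Lambda\tilde U^T$ has range at most 2R. Tile ℤ⁴ by cubes with 4R+1 points per side. The 2R-neighbourhood of each cube embeds in (ℤ/n)⁴. So Δ has norm at most $36\varepsilon_0$ on vectors supported in one cube. Within each of the 16 parity classes of cubes, these neighbourhoods are disjoint. Hence $\|\Delta\|\le576\varepsilon_0$.

Choose $\varepsilon_0$ small in terms of the gap of A. Then the spectral projections of A and $\tilde U\tilde\Lambda\tilde U^T$ below −19 are at distance less than 1. Their Bloch bundles for the lattice nℤ⁴ are therefore isomorphic.

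The second bundle is trivial, since columns of Ũ give a global frame. The pullback of the first under k↦nk is a direct sum of n⁴ translates of 𝓔, so it has $\int\mathrm{ch}_2=\pm6n^4\ne0$. This is a contradiction. ∎

## References

1. J. Jiang, C. Cheng, Q. Sun, *Nonsubsampled graph filter banks and distributed implementation*, arXiv:1709.04107.
2. S. K. Narang, A. Ortega, arXiv:1106.3693 and arXiv:1210.8129.
3. A. Sakiyama, K. Watanabe, Y. Tanaka, A. Ortega, *Two-channel critically-sampled graph filter banks with spectral domain sampling*, arXiv:1804.08811.
4. E. Pavez, B. Girault, A. Ortega, P. A. Chou, *Two channel filter banks on arbitrary graphs with positive semi definite variation operators*, arXiv:2203.02858.
5. J. You, L. Yang, *Spline-like wavelet filterbanks with perfect reconstruction on arbitrary graphs*, arXiv:2209.06385.
6. M. Bonamy et al., *Asymptotic dimension of minor-closed families and Assouad–Nagata dimension of surfaces*, arXiv:2012.02435.
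7. P. Papasoglu, *Polynomial growth and asymptotic dimension*, arXiv:2107.01972. See also A. Bernshteyn, J. Yu, arXiv:2302.04727.
8. Q. An, Z. Liu, *Complexity rank one implies real rank zero*, arXiv:2608.12089.
9. K. Li, R. Willett, *Low-dimensional properties of uniform Roe algebras*, J. London Math. Soc. 97 (2018).
10. H. Lin, *Almost commuting selfadjoint matrices and applications*, Fields Inst. Commun. 13 (1997).
11. I. Kachkovskiy, Y. Safarov, *Distance to normal elements in C\*-algebras of real rank zero*, J. Amer. Math. Soc. 29 (2016).
12. T. A. Loring, A. P. W. Sørensen, *Almost commuting self-adjoint matrices: the real and self-dual cases*, arXiv:1012.3494.
13. K. R. Davidson, *Almost commuting Hermitian matrices*, Math. Scand. 56 (1985).
14. J. L. Boersema, T. A. Loring, E. Ruiz, *Pictures of KK-theory for real C\*-algebras and almost commuting matrices*, Banach J. Math. Anal. 10 (2016).
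15. D. Herrera, arXiv:2412.20795 and arXiv:2609.15057.
16. A. Nenciu, G. Nenciu, *The existence of generalised Wannier functions for one-dimensional systems*, Comm. Math. Phys. 190 (1998).
17. G. Panati, *Triviality of Bloch and Bloch–Dirac bundles*, Ann. Henri Poincaré 8 (2007).
18. J. Lu, K. D. Stubbs, A. B. Watson, *Existence and computation of generalized Wannier functions for non-periodic systems in two dimensions and higher*, Arch. Ration. Mech. Anal. 243 (2022).
19. A. Bols, *Localization dichotomy for Hall insulators on the lattice*, arXiv:2610.08278.
20. G. Gong, H. Lin, *Almost multiplicative morphisms and almost commuting matrices*, J. Operator Theory 40 (1998).
21. N. Higson, J. Roe, G. Yu, *A coarse Mayer–Vietoris principle*, Math. Proc. Cambridge Philos. Soc. 114 (1993); G. Yu, *The Novikov conjecture for groups with finite asymptotic dimension*, Ann. of Math. 147 (1998).
22. A. Kitaev, *Periodic table for topological insulators and superconductors*, AIP Conf. Proc. 1134 (2009).
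23. H. Schröder, *K-theory for real C\*-algebras and applications*, Pitman Research Notes 290 (1993).
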